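\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\J}{\mathcal J}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Localization effect and failure of the Bethe--Sommerfeld conjecture for periodic media with H\"older coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the spectrum of the periodic problem $-\Delta u=\lambda\rho u$ in $\R^d$, $d\ge2$. The Bethe--Sommerfeld conjecture for photonic and acoustic crystals predicts finitely many gaps. We show that for every $\alpha<1/2$ a generic coefficient in the little H\"older space of order $\alpha$ has infinitely many. For separable coefficients the exponent $1/2$ is sharp. Counterexamples are also given for periodic metrics, for isotropic operators in divergence form and for the three-dimensional Maxwell system. The gaps are produced by a weak locally periodic perturbation, which acts as a large effective potential and confines all waves in a given frequency range.
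\end{abstract}

\section{Introduction}

The subject of this paper is the high-frequency spectrum of the problem
\begin{equation}\label{main}
-\Delta u(x)=\lambda\,\rho(x)\,u(x),\qquad x\in\R^d,\quad d\ge2,
\end{equation}
with a positive periodic coefficient $\rho$. It describes acoustic waves with speed $\rho^{-1/2}$. For $d=2$ it also describes $E$-polarized waves in a photonic crystal with permittivity $\rho$. The spectrum consists of bands, which may be separated by gaps.

The Bethe--Sommerfeld conjecture asserts that a periodic Schr\"odinger operator in dimension $d\ge2$ has only finitely many gaps. Its counterpart for photonic crystals and their acoustic analogues was put forward by Kuchment \cite{Ku01}; see also \cite{Ku16,Vo}. We disprove this counterpart for continuous, and even H\"older continuous, media. Our results are as follows.
\begin{itemize}
\item If $\alpha<1/2$, then every smooth $\rho$ can be approximated in $C^\alpha$ by coefficients for which \eqref{main} has infinitely many gaps. Such coefficients are generic in the sense of Baire.
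\item If $\rho(x)=\rho_1(x_1)+\dots+\rho_d(x_d)$, then the conjecture holds in $C^\alpha$ for $\alpha>1/2$ and fails for $\alpha<1/2$.
\item There can also be infinitely many gaps for periodic Laplace--Beltrami operators, for both polarizations of a planar photonic crystal at once, and for the Maxwell system in an isotropic three-dimensional medium.
\end{itemize}
For the scalar problems no contrast is needed: $\max\rho/\min\rho$ can be arbitrarily close to $1$. Moreover, for \eqref{main} there is a sequence of intervals $[\Lambda,2\Lambda]$, $\Lambda\to\infty$, in which the spectrum has measure less than $\exp(-\Lambda^\gamma)$. We do not decide the conjecture for smooth or piecewise constant non-separable coefficients, for $\alpha=1/2$, or for the three-dimensional Maxwell system with constant permeability.

For Schr\"odinger operators the conjecture was first proved in low dimensions, see for instance \cite{DT,Sk}. Parnovski \cite{Pa} proved it for smooth potentials in every dimension, and Parnovski and Sobolev \cite{PS} included magnetic potentials. In these works the perturbation has lower order than the operator. For \eqref{main} the closest result known to us is that of Vorobets \cite{Vo}: the number of gaps is finite if $d=2$ and $\rho$ is separable and sufficiently smooth.

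In the opposite direction, any prescribed finite number of gaps can be opened by high contrast or degenerating geometry, see \cite{FK,Gr,Po}. There the operator depends on the number of gaps. Damanik, Fillman and Gorodetski \cite{DFG} obtained multidimensional Schr\"odinger operators with Cantor spectrum by adding thin one-dimensional spectra; their potentials are separable and limit-periodic, but not periodic. Filonov \cite{Fi} showed that a periodic operator with H\"older coefficients can have an eigenvalue when $d\ge3$. We know of no earlier uniformly elliptic periodic operator of second order in $\R^d$, $d\ge2$, with infinitely many gaps.

The construction resembles the localization mechanism of Chiad\`o Piat, Pankratova and Piatnitski \cite{CPP}; see also \cite{AP,APa}. In \cite{CPP} a periodic microstructure with a slowly varying coefficient conceals a large parameter. After the leading term is subtracted and an intermediate scale is introduced, a quadratic effective potential appears and confines the low eigenfunctions. Here the slowly varying quantity is the period of a weak microstructure. A formal expansion also gives a large quadratic potential, now a barrier, whose position depends on the wave number. One thin layer therefore stops waves coming from all directions. We place one such layer across each coordinate direction of the cell.

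Several one-dimensional ingredients are borrowed. Layers of slowly varying period are known in optics as chirped mirrors. Resonant H\"older coefficients were used to concentrate waves in \cite{CS,CZ}. The fact that growth of a transfer matrix on a part of the period makes a band short is exploited in \cite{Av}. The proof of our positive result averages over a spectral parameter in the spirit of \cite{CK}.

The proofs combine two-scale expansions with a flux estimate for Bloch waves, homogenization and the Baire category theorem.

\section{Problem statement}

Let $K=[0,1)^d$. Throughout, periodic means $\Z^d$-periodic, and $|\cdot|$ applied to a set is its Lebesgue measure. It is useful to consider the more general problem
\begin{equation}\label{gen}
-\dv(A(x)\nabla u)=\lambda\,\rho(x)\,u,\qquad x\in\R^d,
\end{equation}
under the following conditions.
\begin{itemize}
\item[\textbf{(H1)}] $A$ is a real symmetric periodic matrix, measurable, bounded and uniformly positive definite.
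\item[\textbf{(H2)}] $\rho$ is periodic and measurable, and lies between two positive constants.
\end{itemize}
We write $\sigma(A,\rho)$ for the spectrum of the corresponding self-adjoint operator in $L^2(\R^d,\rho\,dx)$. A scalar $a$ is identified with the matrix $a\,\Id$, and $\sigma(\rho)=\sigma(1,\rho)$. A \emph{gap} of a closed subset of $\R$ is a bounded component of its complement.

For $\theta\in\R^d$ put
$$
H^1_\theta=\{u\in H^1_{\rm loc}(\R^d):\ u(x+n)=e^{i\theta\cdot n}u(x)\ \text{for all } n\in\Z^d\}.
$$
A \emph{Bloch solution} of \eqref{gen} is a nonzero $u\in H^1_\theta$ such that
\begin{equation}\label{weak}
\int_K A\nabla u\cdot\nabla\bar v\,dx=\lambda\int_K\rho\,u\,\bar v\,dx,\qquad v\in H^1_\theta .
\end{equation}
The next statement is the basic result of Floquet theory, see \cite{Ku01,Ku16}. It holds for $d=1$ too.

\begin{lemma}\label{floquet}
The eigenvalues $0\le\lambda_1(\theta)\le\lambda_2(\theta)\le\dots$ of \eqref{weak} are continuous and $2\pi\Z^d$-periodic in $\theta$, and tend to infinity uniformly. The set $\sigma(A,\rho)$ is the union of the bands $B_j=\lambda_j(\R^d)$. Thus $\lambda\in\sigma(A,\rho)$ if and only if \eqref{gen} has a Bloch solution.
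\end{lemma}

The spectrum is unbounded. Hence it has infinitely many gaps exactly when it contains no half-line.

For $0\le\alpha<1$ let $X^\alpha$ be the closure of the smooth real periodic functions in the $C^\alpha$ norm $\|\cdot\|_\alpha$. In particular, $X^0$ consists of all continuous periodic functions. Let $X^\alpha_+$ be the open subset of positive functions. A property is \emph{generic} if it holds on a countable intersection of open dense sets; such an intersection is dense. We call $\rho$ \emph{separable} if $\rho(x)=\sum_i\rho_i(x_i)$.

We first state the main result qualitatively. Theorem~\ref{full} adds an estimate for the measure of the spectrum.

\begin{theorem}\label{short}
Let $d\ge2$ and $0\le\alpha<1/2$. For generic $\rho\in X^\alpha_+$ the set $\sigma(\rho)$ has infinitely many gaps. The same holds generically among the separable elements of $X^\alpha_+$.
\end{theorem}

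\begin{theorem}\label{sharp}
Let $d\ge2$, and let $\rho$ be positive, periodic, separable and of class $C^\alpha$ with $\alpha>1/2$. Then $\sigma(\rho)$ has finitely many gaps.
\end{theorem}

\begin{remark}\rm
Theorem~\ref{short} has analogues for other wave equations. The Laplace--Beltrami operator of the metric $\rho\,|dx|^2$ has spectrum $\sigma(\rho^{d/2-1},\rho^{d/2})$. In a planar nonmagnetic crystal with permittivity $\rho$, the two polarizations of in-plane waves have spectra $\sigma(1,\rho)$ and $\sigma(\rho^{-1},1)$. The Maxwell operator $\mathcal M=\rho^{-1}\curl\mu^{-1}\curl$ with permittivity $\rho$ and permeability $\mu$ is defined in $L^2(\R^3,\rho\,dx;\mathbb C^3)$ by the form $\int\mu^{-1}|\curl E|^2dx$ on $H(\curl)$.
\end{remark}

\begin{theorem}\label{other}
Let $d\ge2$ and $0<\alpha<1/2$.
\begin{enumerate}
\item For generic $\rho\in X^\alpha_+$ the Laplace--Beltrami operator of $\rho\,|dx|^2$ has infinitely many gaps.
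\item For generic $\rho\in X^0_+$ the union $\sigma(1,\rho)\cup\sigma(\rho^{-1},1)$ has infinitely many gaps.
\item For every $\eta>0$ there are positive periodic scalar functions $\rho,\mu\in C^\alpha(\R^3)$ such that $|\sigma(\mathcal M)\cap[0,\Lambda]|\le\eta\Lambda$ for all $\Lambda\ge1$. If $\eta<1$, then $\mathcal M$ has infinitely many gaps.
\end{enumerate}
\end{theorem}

\section{Proof of Theorem~\ref{short}}

\subsection{Preliminaries. Estimates for the flux}

The length of a band is controlled by the flux of its Bloch solutions.

\begin{lemma}\label{velocity}
Let $d\ge1$ and let $A=a$ be scalar. On each line parallel to the $\theta_i$-axis the function $\lambda_j$ is piecewise analytic. Outside a discrete subset of the line,
\begin{equation}\label{FH}
\frac{\partial\lambda_j}{\partial\theta_i}=2\int_K a\,\im(\bar u\,\partial_iu)\,dx
\end{equation}
for some Bloch solution $u$ with eigenvalue $\lambda_j(\theta)$ and $\int_K\rho|u|^2dx=1$.
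\end{lemma}

\begin{proof}
The substitution $u=e^{i\theta\cdot x}\phi$ gives the forms $\int_Ka|(\nabla+i\theta)\phi|^2dx$ on the fixed space of periodic $H^1$ functions. They depend analytically on $\theta_i$. By \cite[Chapter VII]{Ka} the eigenpairs can be arranged in analytic branches. Differentiating along a branch gives \eqref{FH}.
\end{proof}

For a function of one variable put $\J(w)=\im(\bar w\,w')$. If $w''+Vw=0$ with real $V$, then $\J(w)$ is constant. A constant potential barrier makes it small.

\begin{lemma}\label{barrier}
Let $w''=k^2w$ on an interval $I$ of length $L$. There is $k_0=k_0(L)$ such that for $k\ge k_0$
$$
|\J(w)|\le e^{-kL/2}\int_I|w|^2dt.
$$
\end{lemma}

\begin{proof}
Put the origin at the centre of $I$ and write $w=c_+e^{kt}+c_-e^{-kt}$. Then $|\J(w)|\le k(|c_+|^2+|c_-|^2)$, while
$$
\int_I|w|^2dt\ge(|c_+|^2+|c_-|^2)\big(k^{-1}\sinh kL-L\big).
$$
The claim follows.
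\end{proof}

\subsection{Change of unknowns. Rescaled problem}\label{constr}

Fix a smooth positive periodic function $\rho_0$, exponents $0\le\alpha<\beta<1/2$, and a number $0<\eta<\frac12\min\rho_0$. We construct a coefficient $\rho_\ve$ adapted to eigenvalues of order $\ve^{-2}$. Constants may depend on the fixed data, but not on $\ve$ or $\theta$.

First we flatten $\rho_0$ near the faces of $K$. Take $\chi\in C_0^\infty(-2,2)$ equal to $1$ on $[-1,1]$. For $0<\ell<1/4$ set
$$
\varphi(t)=t-\sum_{n\in\Z}(t-n)\,\chi\Big(\frac{t-n}\ell\Big),\qquad
\rho_*(x)=\rho_0(\varphi(x_1),\dots,\varphi(x_d)).
$$
The function $\rho_*$ is smooth and periodic, and it does not depend on $x_i$ in the layer $0\le x_i\le\ell$. The difference $\rho_*-\rho_0$ is $O(\ell)$ and its gradient is bounded uniformly in $\ell$. So $\|\rho_*-\rho_0\|_\alpha\le C\ell^{1-\alpha}$, and we fix $\ell$ for which this is at most $\eta/3$.

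Choose $\chi_1\in C_0^\infty(0,\ell/2)$ and $\chi_2\in C_0^\infty(\ell/2,\ell)$ with values in $[0,1]$, equal to $1$ on nondegenerate closed intervals $I_1$ and $I_2$ respectively. Fix $b\in(0,1)$ so small that the periodic extension of $b\chi_1$ has $C^\alpha$ norm at most $\eta/(3d)$. Put $\kappa_*=3(\max\rho_0+1)$. Let $S$ be a quadratic polynomial whose derivative maps the left half of $I_2$ onto $[\sqrt b,\,2\sqrt{\kappa_*}]$. Define
$$
v_\ve(t)=-b\,\chi_1(t)+\ve^\beta\chi_2(t)\cos\frac{S(t)}\ve,\qquad 0\le t\le1,
$$
extend $v_\ve$ periodically, and set
\begin{equation}\label{rhoeps}
\rho_\ve(x)=\rho_*(x)+\sum_{i=1}^dv_\ve(x_i).
\end{equation}
The oscillating term has $C^\alpha$ norm $O(\ve^{\beta-\alpha})$. Therefore
\begin{equation}\label{close}
\|\rho_\ve-\rho_0\|_\alpha\le\eta\qquad\text{for small }\ve.
\end{equation}
If $\rho_0$ is separable, so is $\rho_\ve$.

Let $u\in H^1_\theta$ be a Bloch solution of \eqref{main} with $\rho=\rho_\ve$ and
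$$
\tau=\ve^2\lambda\in[1/2,\,3].
$$
It is smooth. Fix $i$, write $t=x_i$, and let $x'$ denote the other variables. In the layer $0\le t\le\ell$ the variables separate, whatever $\rho_0$ is:
$$
\rho_\ve(x)=\hat\rho(x')+v_\ve(t),\qquad \hat\rho\le\max\rho_0+1 .
$$
Consider $-\ve^2\Delta_{x'}-\tau\hat\rho$ in $L^2((0,1)^{d-1})$, with the quasi-periodicity conditions satisfied by $u$. Let $e_m$ be an orthonormal eigenbasis and $-\kappa_m$ the eigenvalues. The coefficients $u_m(t)=\int u\,\bar e_m\,dx'$ satisfy
\begin{equation}\label{modes}
\ve^2u_m''+(\kappa_m+\tau v_\ve(t))\,u_m=0,\quad 0\le t\le\ell,\qquad\kappa_m\le\kappa_* .
\end{equation}
The upper bound is all we shall need to know about the numbers $\kappa_m$.

Modes with $\kappa_m\le b/4$ are stopped by the constant barrier on $I_1$. Every other mode is in resonance with the oscillation at some point $t_0\in I_2$. Near that point it satisfies an equation of the form
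\begin{equation}\label{ode}
\ve^2w''+V(t)\,w=0,\qquad t\in I=[t_0,t_0+\delta],\quad\delta=\ve^\beta .
\end{equation}
Here $V\in C(I)$ and $S\in C^2(I)$ are real, and for some $M\ge1$
\begin{equation}\label{hyp}
\begin{gathered}
\xi,\tau\in[M^{-1},M],\qquad S'(t_0)=2\xi,\qquad|S''|\le M,\\
|V-\xi^2-\tau\delta\cos(S/\ve)|\le M\delta^2 .
\end{gathered}
\end{equation}
In \eqref{modes} one has $\xi=\sqrt{\kappa_m}$ and the last difference is zero. The remainder is allowed for use in Section~\ref{maxwell}.

For a real solution of \eqref{ode} we remove the leading oscillation by putting
$$
Y=e^{-i\zeta/2}(\ve w'+i\xi w),\qquad\zeta=S(t)/\ve .
$$
Direct differentiation gives
$$
\ve Y'=iDY+\frac{i(V-\xi^2)}{2\xi}\big(Y-e^{-i\zeta}\bar Y\big),\qquad D=\xi-\frac{S'}2 .
$$
We identify $\mathbb C$ with $\R^2$, set $g=\tau/(4\xi)$, and introduce the real-linear maps
$$
\Gamma Y=-i\bar Y,\qquad B(\zeta)Y=ig\big(2Y\cos\zeta-e^{-2i\zeta}\bar Y\big).
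$$
The map $\Gamma$ is an orthogonal reflection, and $B$ is $2\pi$-periodic with mean zero. By \eqref{hyp},
\begin{equation}\label{Yeq}
\ve Y'=iDY+g\delta\,\Gamma Y+\delta B(\zeta)Y+O(\delta^2|Y|).
\end{equation}

\subsubsection{Formal asymptotic expansion}

This paragraph explains the choice of scales and is not used in the proof. Put $z=(t-t_0)/\delta$ and $h=\ve/\delta^2=\ve^{1-2\beta}$, and look for $Y$ in the form $y(z)+\delta N(\zeta)y(z)+\cdots$ with $N$ periodic. The oscillating terms of order $\delta$ give the cell problem $2\xi N'=B$. When $S''=s$ is constant, the mean terms give $h\,y_z=-\frac i2sz\,y-ig\bar y$. Differentiating once more, we obtain
$$
-h^2y_{zz}+\Big(g^2-\frac{s^2z^2}4\Big)y=\frac{ish}2\,y .
$$
This is a harmonic oscillator with the sign of the potential reversed, and $h^{-1}$ is the hidden large parameter. Across the barrier $|sz|<2g$ a wave should be damped by a factor $e^{-c/h}$. This factor is small precisely when $\beta<1/2$.

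\subsubsection{Justification}

\begin{lemma}\label{bragg}
Let $M\ge1$ and $0<\beta<1/2$. There are $c,\ve_0>0$, depending only on $M$ and $\beta$, with the following property. If $\ve<\ve_0$ and \eqref{hyp} holds, then every complex solution of \eqref{ode} satisfies
$$
|\J(w)|\le\exp(-c\,\ve^{2\beta-1})\int_I\big(|w|^2+\ve^2|w'|^2\big)\,dt .
$$
\end{lemma}

\begin{proof}
We first find a real solution that grows. The map $N(\zeta)=(2\xi)^{-1}\int_0^\zeta B$ is periodic, and hence bounded. Define $y$ by $Y=(\Id+\delta N(\zeta))y$. On $I$ we have $D=O(\delta)$ and
$$
\ve\frac d{dt}\big(\delta N(\zeta)\big)=\delta\frac{S'}{2\xi}B(\zeta)=\delta B(\zeta)+O(\delta^2).
$$
So \eqref{Yeq} becomes
$$
\ve y'=iDy+g\delta\,\Gamma y+O(\delta^2|y|).
$$
Let $t_1=t_0+\delta/(8M^3)$. Since $g\ge1/(4M^2)$, we have $|D|\le g\delta/4$ on $[t_0,t_1]$. For small $\ve$ the quadratic form $Q=\Gamma y\cdot y$ therefore satisfies on this interval
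$$
\ve Q'=2\,\Gamma y\cdot\ve y'\ge2\big(g\delta-|D|-C\delta^2\big)|y|^2\ge g\delta|y|^2\ge g\delta\,Q .
$$
Choose the solution with $|y(t_0)|=1$ and $\Gamma y(t_0)=y(t_0)$. Then
$$
|y(t_1)|^2\ge Q(t_1)\ge\exp\big(g\delta(t_1-t_0)/\ve\big).
$$
Let $T$ be the real matrix that carries $W=(w,\ve w')$ from $t_0$ to $t_1$. The lengths $|W|$ and $|y|$ are comparable, so
\begin{equation}\label{growth}
\|T\|\ge C^{-1}\exp(c_1\ve^{2\beta-1}),\qquad c_1>0 .
\end{equation}

Now let $w$ be a complex solution with $\J(w)\ne0$. Let $Z(t)$ be the real $2\times2$ matrix whose columns are the real and imaginary parts of $W(t)$. Then $\det Z=\ve\J(w)$, $\|Z\|\le|W|$ and $T=Z(t_1)Z(t_0)^{-1}$. For $2\times2$ matrices $\|Z^{-1}\|=\|Z\|/|\det Z|$. Consequently,
$$
\ve|\J(w)|\le\|T\|^{-1}\max_I|W|^2 .
$$
Finally, $|W'|\le C\ve^{-1}|W|$ and $|I|\ge\ve$, which gives $\max_I|W|^2\le C\ve^{-1}\int_I|W|^2dt$. The lemma follows from \eqref{growth}, with $c=c_1/2$.
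\end{proof}

\begin{proposition}\label{thin}
For the coefficient \eqref{rhoeps} there is $c>0$ such that, for all sufficiently small $\ve$,
$$
\big|\sigma(\rho_\ve)\cap[\ve^{-2},2\ve^{-2}]\big|\le\exp(-c\,\ve^{2\beta-1}).
$$
\end{proposition}

\begin{proof}
Let $u$ be a Bloch solution with $\tau=\ve^2\lambda\in[1/2,3]$ and $\int_K\rho_\ve|u|^2dx=1$. Fix $i$ and consider the modes \eqref{modes}.

If $\kappa_m\le b/4$, then $u_m''=k^2u_m$ on $I_1$, where $k=\ve^{-1}\sqrt{\tau b-\kappa_m}\ge\sqrt b/(2\ve)$. In this case Lemma~\ref{barrier} applies. If $b/4<\kappa_m\le\kappa_*$, then $S'(t_0)=2\sqrt{\kappa_m}$ at a point $t_0$ in the left half of $I_2$. For small $\ve$ we have $[t_0,t_0+\delta]\subset I_2$, and Lemma~\ref{bragg} applies with $M$ independent of $m$, $\theta$, $\tau$ and $\ve$. In both cases
\begin{equation}\label{modeflux}
|\J(u_m)|\le q_\ve\int_0^\ell\big(|u_m|^2+\ve^2|u_m'|^2\big)dt,\qquad q_\ve=\exp(-c_2\ve^{2\beta-1}),
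\end{equation}
with a common constant $c_2>0$. Different modes are estimated on different subintervals, but each $\J(u_m)$ is constant on all of $[0,\ell]$.

The field $\im(\bar u\nabla u)$ is periodic and divergence free. Its flux through the section $K\cap\{x_i=t\}$ is thus independent of $t$. We compute it for $t\in[0,\ell]$ by Parseval's identity and use \eqref{modeflux}:
$$
\Big|\int_K\im(\bar u\,\partial_iu)\,dx\Big|=\Big|\sum_m\J(u_m)\Big|
\le q_\ve\int_K\big(|u|^2+\ve^2|\nabla u|^2\big)dx\le Cq_\ve .
$$
Here we used $\ve^2\int_K|\nabla u|^2dx=\tau\le3$.

By Lemma~\ref{velocity}, the function $\lambda_j$ truncated at the levels $\frac12\ve^{-2}$ and $3\ve^{-2}$ is Lipschitz in each $\theta_i$ with constant $Cq_\ve$. By periodicity its oscillation is $O(q_\ve)$. Hence every band that meets $[\ve^{-2},2\ve^{-2}]$ has length $O(q_\ve)$, uniformly in $j$.

By the min-max principle, $\lambda_j(\theta)\max\rho_\ve$ is at least the $j$th Neumann eigenvalue of the cube. So there are $O(\ve^{-d})$ such bands, and the claim holds with $c=c_2/2$.
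\end{proof}

\begin{corollary}\label{prescribed}
Let $\rho_0$ be smooth, positive and periodic, and let $0\le\alpha<1/2$, $\eta>0$. For every sufficiently large $\lambda$ there is a smooth positive periodic $\tilde\rho$ with $\|\tilde\rho-\rho_0\|_\alpha\le\eta$ and $\lambda\notin\sigma(\tilde\rho)$.
\end{corollary}

\begin{proof}
We may assume that $\eta$ is small. Construct $\rho_\ve$ with $\eta/2$ in place of $\eta$, and take $\ve=\lambda^{-1/2}$. By Proposition~\ref{thin} there is $s\in[1,1+\ve^2]$ with $s\lambda\notin\sigma(\rho_\ve)$. Put $\tilde\rho=s\rho_\ve$.
\end{proof}

We can now give the complete form of the main result. It contains Theorem~\ref{short}.

\begin{theorem}\label{full}
Let $d\ge2$, $0\le\alpha<1/2$ and $0<\gamma<1/2-\alpha$. For generic $\rho\in X^\alpha_+$ there is a sequence $\Lambda_n\to\infty$ such that
$$
|\sigma(\rho)\cap[\Lambda_n,2\Lambda_n]|<\exp(-\Lambda_n^\gamma).
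$$
The same holds generically among the separable elements of $X^\alpha_+$.
\end{theorem}

\begin{proof}
Let $G_n$ be the set of $\rho\in X^\alpha_+$ such that $|\sigma(\rho)\cap[\Lambda,2\Lambda]|<\exp(-\Lambda^\gamma)$ for some $\Lambda>n$. By the min-max principle the band edges depend continuously on $\rho$ in the uniform norm. Locally in $\rho$, only finitely many bands can meet $[\Lambda,2\Lambda]$. Thus $G_n$ is open.

Choose $\beta\in(\alpha,\frac12-\gamma)$ and apply Proposition~\ref{thin} with $\Lambda=\ve^{-2}$. Since $\ve^{2\beta-1}=\Lambda^{1/2-\beta}$, we get $\rho_\ve\in G_n$ for small $\ve$. By \eqref{close} and the density of smooth functions, $G_n$ is dense. Every element of $\bigcap_nG_n$ has the stated property.

The separable functions form a closed subspace of $X^\alpha$. Both mollification and the construction \eqref{rhoeps} preserve it, so the same proof applies there.
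\end{proof}

\section{Proof of Theorem~\ref{sharp}}

We may assume that $1/2<\alpha<1$. The point is that a coefficient of this regularity can reflect only a small fraction of the modes.

\begin{lemma}\label{most}
Let $r\in C^\alpha(\R)$ be periodic, with $r\ge2m>0$. The set of $s\in[-m/2,m/2]$ for which $\ve^2w''+(r+s)w=0$ has no Bloch solution has measure tending to zero as $\ve\to0$.
\end{lemma}

\begin{proof}
Let $r_\ve$ be the mollification of $r$ at scale $\ve$. Then $r_\ve\ge2m$, $|r-r_\ve|\le C\ve^\alpha$ and $|r_\ve'|\le C\ve^{\alpha-1}$. For $|s|\le m$ put
$$
p=\sqrt{r_\ve+s},\qquad
\Phi(t,s)=\int_0^t\Big(p+\frac{r-r_\ve}{2p}\Big)dt',\qquad
f=-\frac{p'}{2p}-\frac{i(r-r_\ve)}{2\ve p}.
$$
For a real solution $w$, the function $y=e^{-i\Phi/\ve}(\ve p^{-1/2}w'+ip^{1/2}w)$ satisfies
\begin{equation}\label{yeq}
y'=G\bar y,\qquad G=f\,e^{-2i\Phi/\ve}.
\end{equation}
We have $|\partial_s^kf|\le C\ve^{\alpha-1}$ for $k\le2$. For small $\ve$ the difference $\Psi=\Phi(t,s)-\Phi(t',s)$ satisfies
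$$
|\partial_s\Psi|\ge c|t-t'|,\qquad|\partial_s^k\Psi|\le C|t-t'|\quad(k\le3).
$$
Take a nonnegative $\chi\in C_0^\infty(-m,m)$ equal to $1$ on $[-m/2,m/2]$. For an interval $I\subset[0,1]$ we expand the square and integrate by parts twice in $s$. This gives
$$
\int\chi(s)\Big|\int_IG\,dt\Big|^2ds
\le C\ve^{2\alpha-2}\int_I\int_I\Big(1+\frac{|t-t'|}\ve\Big)^{-2}dt\,dt'
\le C\ve^{2\alpha-1}|I| .
$$

Let $\eta=\ve^{\alpha-1/2}$ and $n=\lceil\log_2(1/\ve)\rceil$. We sum over the dyadic intervals $I\subset[0,1]$ of length at least $2^{-n}$ and apply Chebyshev's inequality. It follows that $\sum_I|\int_IG\,dt|^2\le\eta$ for all $s\in[-m/2,m/2]$ outside a set of measure $O(n\eta)$. Note that $n\eta\to0$, and that $2^{-n}\|G\|_\infty^2\le C\eta^2\le\eta$ for small $\ve$. For these $s$, Lemma~\ref{dyadic} shows that the propagator of \eqref{yeq} over $[0,1]$ is $\Id+O(\sqrt\eta)$.

Since $p$ is periodic, the monodromy matrix of the original equation is similar to this propagator followed by a rotation through $\Phi(1,s)/\ve$. Its trace is
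$$
2\cos\big(\Phi(1,s)/\ve\big)+O(\sqrt\eta).
$$
We have $c\le\partial_s\Phi(1,s)\le C$. So the trace lies in $[-2,2]$ outside a further set of measure $O(\eta^{1/4})$. Whenever it does, there is a Bloch solution.
\end{proof}

Now let $\rho=\sum_i\rho_i(x_i)$. As $\sum_i\min\rho_i>0$, we may shift constants between the summands so that $\rho_i\ge2m>0$ for all $i$. Let $\lambda=\ve^{-2}$ be large. Call $s$ \emph{good for $i$} if $\ve^2w''+(\rho_i+s)w=0$ has a Bloch solution.

By Lemma~\ref{most}, for each $i\ge3$ there is a good $s_i$ with $|s_i|\le m/(4d)$. By the same lemma there is $s_1\in[-m/4,m/4]$, good for $1$, such that $s_2=-s_1-\sum_{i\ge3}s_i$ is good for $2$. Since $\sum_is_i=0$, the product $\prod_iw_i(x_i)$ of the corresponding solutions is a Bloch solution of \eqref{main}. Thus $\sigma(\rho)$ contains a half-line, which proves Theorem~\ref{sharp}.

\section{Proof of Theorem~\ref{other}}

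In the first two statements, the coefficients for which some $\lambda>n$ lies outside the relevant spectra form an open set, by Lemma~\ref{stable}. It remains to approximate a given smooth positive $\rho_0$ by such coefficients. We shall use the identity
\begin{equation}\label{liouville}
\dv(\psi^2\nabla u)=\psi\,\Delta w-w\,\Delta\psi,\qquad w=\psi u .
\end{equation}

\subsection{Periodic metrics}

For $d=2$ the first statement is Theorem~\ref{short}. Let $d\ge3$ and $p=4/(d-2)$, and write $\rho=\psi^p$, $\rho_0=\psi_0^p$. Take a small $\eta$, a large $\lambda=\ve^{-2}$, and $\tilde\rho$ from Corollary~\ref{prescribed}. By \eqref{liouville}, the Laplace--Beltrami equation $-\dv(\psi^2\nabla u)=\lambda\psi^2\rho u$ is equivalent to $-\Delta w=\lambda\tilde\rho w$, provided that
\begin{equation}\label{logistic}
-\ve^2\Delta\psi+\psi^{1+p}=\tilde\rho\,\psi .
\end{equation}
With $\psi=\psi_0+\phi$ and $L=-\ve^2\Delta+p\rho_0$, this equation reads
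$$
\phi=L^{-1}\Big[\ve^2\Delta\psi_0+(\tilde\rho-\rho_0)(\psi_0+\phi)-\mathcal N(\phi)\Big],
$$
where $\mathcal N(\phi)=(\psi_0+\phi)^{1+p}-\psi_0^{1+p}-(1+p)\rho_0\phi$.

By the maximum principle, $L^{-1}$ is bounded on periodic functions in the uniform norm, independently of $\ve$. Let the subscript $h$ denote translation by $h$. If $L\phi=F$, then
$$
L(\phi_h-\phi)=F_h-F-p\big((\rho_0)_h-\rho_0\big)\phi_h .
$$
Hence $L^{-1}$ is also bounded in $C^\alpha$ independently of $\ve$. The map $\mathcal N$ is smooth near $0$ in $C^\alpha$ and vanishes there to second order. The contraction principle gives a solution with $\|\phi\|_\alpha\le C(\eta+\ve^2)$, and it is smooth by elliptic regularity.

Thus $\|\rho-\rho_0\|_\alpha\le C(\eta+\ve^2)$. By Lemma~\ref{floquet}, $\lambda$ is not in the spectrum of the metric $\rho\,|dx|^2$.

\subsection{Common gaps of two operators}

We first allow two independent coefficients, one of them a matrix. We then realize both by a single scalar microstructure. The approximation of anisotropic media by isotropic ones goes back to \cite{MS}.

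Fix a small $\varkappa>0$, then $\eta>0$ small compared with $\varkappa$, and then a large $\lambda\ge1/\eta$. Corollary~\ref{prescribed} gives smooth $\rho_1$ and $\rho_2$ with
$$
\|\rho_1-(1+\varkappa)\rho_0\|_\alpha\le\eta,\qquad\|\rho_2-\rho_0\|_\alpha\le\eta,\qquad\lambda\notin\sigma(\rho_1)\cup\sigma(\rho_2).
$$
Apply \eqref{liouville} with $\psi=\rho_0^{-1/2}$. It shows that $\lambda\notin\sigma(\rho_0^{-1},r)$, where
$$
r=\rho_0^{-1}\Big(\rho_2+\frac{\Delta\psi}{\lambda\psi}\Big),\qquad\|r-1\|_\alpha\le C\eta .
$$

The weight $r$ can be removed by a change of variables. The map $\phi\mapsto\det(\Id+D^2\phi)-1$ takes periodic $C^{2,\alpha}$ functions of mean zero to periodic $C^\alpha$ functions of mean zero. Its derivative at $0$ is the isomorphism $\Delta$. The inverse function theorem gives $\phi$ with $\|\phi\|_{C^{2,\alpha}}\le C\eta$ such that $F(x)=x+\nabla\phi(x)$ has Jacobian $r/\int_Kr$. This $F$ is a diffeomorphism commuting with integer translations, so it preserves the spaces $H^1_\theta$. Changing variables in \eqref{weak}, we find
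$$
\lambda\notin\sigma(A,1),\qquad A=\Big(\frac{DF\,DF^T}{\rho_0\,r}\Big)\circ F^{-1}=\rho_0^{-1}\Id+O(\eta).
$$

Divide $K$ into small equal cubes and freeze $\rho_1$ and $A$ at their centres. If the cubes are small enough, Lemma~\ref{stable} shows that still $\lambda\notin\sigma(1,\rho_1)\cup\sigma(A,1)$. On a given cube let $e_i$ be an orthonormal eigenbasis of $A$, with eigenvalues $a_i$. Then $\rho_1a_i=1+\varkappa+O(\eta)$, and so
$$
m_i:=\frac1{\rho_1a_i}\Big(\prod_j\rho_1a_j\Big)^{1/(d-1)}=(1+\varkappa)^{1/(d-1)}+O(\eta)>1 .
$$
These numbers satisfy $\prod_{j\ne i}m_j=\rho_1a_i$. Put $s_i=(1-m_i^{-2})^{1/2}=O(\sqrt\varkappa)$. Define on this cube
$$
\rho^N(x)=\rho_1\prod_{i=1}^d\big(1+s_i\cos(Ne_i\cdot x)\big),
$$
and extend the resulting function periodically from $K$. It is uniformly within $O(\sqrt\varkappa)$ of $\rho_0$, and $\rho^N\to\rho_1$ weakly-$*$ as $N\to\infty$.

On each cube the homogenized matrix of $1/\rho^N$ is $A$. Indeed, in the variables $y_i=Ne_i\cdot x$ the field $(1+s_i\cos y_i)e_i$ is a gradient with mean $e_i$. Its flux
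$$
\rho_1^{-1}\prod_{j\ne i}(1+s_j\cos y_j)^{-1}\,e_i
$$
is divergence free and has mean $\rho_1^{-1}\prod_{j\ne i}m_j\,e_i=a_ie_i$.

By Lemma~\ref{stable}, $\lambda\notin\sigma(1,\rho^N)\cup\sigma(1/\rho^N,1)$ for some large $N$. By the same lemma this persists under a sufficiently fine mollification of $\rho^N$. The mollified function is continuous and within $O(\sqrt\varkappa)$ of $\rho_0$. The second statement is proved.

\subsection{The Maxwell system}\label{maxwell}

Take $\rho=p(x_1)p(x_2)p(x_3)$ and $\mu=1/\rho$, where $p=e^{2f}$ and $f$ is periodic. Let $\Sigma=\bigcup_jB_j$ be the spectrum of the one-dimensional problem
\begin{equation}\label{imp}
-(pu')'=\lambda pu .
\end{equation}
By Lemma~\ref{product}, $\sigma(\mathcal M)\subset\Sigma+\Sigma+\Sigma$. We choose $f$ so that the whole of $\Sigma$ has small measure.

Fix $\beta\in(\alpha,1/2)$ and $\nu\in(0,1)$ with $\beta(1-\nu)\ge\alpha$. Put $\ell_n=2^{-\nu n}$ and $\ve_n=2^{-(1-\nu)n}$. For $n\ge n_0$, with $n_0$ large, choose disjoint intervals $[t_n,t_n+\ell_n]\subset(0,1/2)$. Let $\chi\in C_0^\infty(0,1)$ take values in $[0,1]$ and equal $1$ on $[1/4,3/4]$. Set
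$$
f(t_n+\ell_ny)=\ve_n^\beta\,\chi(y)\cos(4y^2/\ve_n),\qquad0\le y\le1,
$$
and $f=0$ elsewhere on $[0,1/2]$. On $[1/2,1]$ set $f(t)=R\min(t-\frac12,1-t)$, where $R$ is large. On the $n$th interval $|f|\le2^{-\alpha n}$ and $|f'|\le C2^{(1-\alpha)n}$, and $f$ vanishes at the endpoints. Hence $f\in C^\alpha$. The constants below do not depend on $R$.

Let $u$ be a Bloch solution of \eqref{imp} with $\lambda=\omega^2$, $\omega\ge0$, and $\int_0^1p|u|^2dt=1$. Wherever $f$ is smooth, $w=e^fu$ satisfies
$$
w''+(\omega^2-f''-f'^2)\,w=0,
$$
and $\J(w)$ equals the constant $J=p\,\im(\bar uu')$.

If $\omega\le R/2$, then Lemma~\ref{barrier} on $[1/2,3/4]$ gives $|J|\le e^{-R/10}$.

If $\omega>R/2$, choose $n$ with $\xi=2^{-n}\omega\in[1,2]$. For large $R$ this $n$ is large. In the variable $y$ we obtain \eqref{ode} with $\ve=\ve_n$, $S=4y^2$ and $t_0=\xi/4$. On $[\xi/4,\xi/4+\delta]$,
$$
V=\xi^2-\ve_n^2(f_{yy}+f_y^2)=\xi^2+4\xi^2\delta\cos(S/\ve_n)+O(\delta^2).
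$$
So \eqref{hyp} holds with $\tau=4\xi^2$ and an absolute constant $M$. Moreover, $\ve_nw_y=2^{-n}e^f(u'+f'u)$, whence $\int_0^1(|w|^2+\ve_n^2|w_y|^2)\,dy\le C/\ell_n$. Lemma~\ref{bragg} gives
$$
|J|\le C\ell_n^{-2}\exp(-c\,\ve_n^{2\beta-1}),
$$
which decays faster than any power of $\omega$.

For large $R$, Lemma~\ref{velocity} now yields in both cases
\begin{equation}\label{slope}
|\lambda_j'(\theta)|\le\big(R^2+\lambda_j(\theta)\big)^{-1}\qquad\text{for almost all }\theta .
\end{equation}

To count the bands we impose Neumann conditions at $0$, $\frac12$, $\frac34$ and $1$. On $[0,1/2]$ we have $e^{-2}\le p\le e^2$. On each of the other two intervals the Neumann eigenvalues are $0$ and $R^2+(4\pi k)^2$, $k\ge1$. So the number $N(\Lambda)$ of bands meeting $[0,\Lambda]$ is at most $C_0(1+\sqrt\Lambda)$, with an absolute constant $C_0$. In particular $\min B_j\ge(j/C_0-1)_+^2$, and \eqref{slope} gives
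$$
\sum_j|B_j|\le\sum_j\frac{2\pi}{R^2+(j/C_0-1)_+^2}\le\frac CR .
$$
Each set $B_j+B_k+B_l$ is an interval of length $|B_j|+|B_k|+|B_l|$. Therefore, for $\Lambda\ge1$,
$$
|\sigma(\mathcal M)\cap[0,\Lambda]|\le3N(\Lambda)^2\sum_j|B_j|\le\frac{C\Lambda}R .
$$
This is at most $\eta\Lambda$ for large $R$. Since $\mathcal M$ is unbounded, for $\eta<1$ it has infinitely many gaps. Theorem~\ref{other} is proved.

\section{Auxiliary results}

We use the following standard property of periodic homogenization \cite{JKO,MT}. Let $A_n(x)=a(nx)$ on a cube $Q$, where $a$ is bounded, uniformly elliptic and periodic with respect to some lattice, and let $A$ be its homogenized matrix. If $u_n\rightharpoonup u$ in $H^1(Q)$ and $\dv(A_n\nabla u_n)$ converges strongly in $H^{-1}(Q)$, then $A_n\nabla u_n\rightharpoonup A\nabla u$ in $L^2(Q)$.

\begin{lemma}\label{stable}
Let $(A_n,\rho_n)$ satisfy \textbf{\upshape(H1)--(H2)} with uniform bounds, and let $\rho_n\to\rho$ weakly-$*$ in $L^\infty$. Suppose that either $A_n\to A$ almost everywhere, or $A_n$ and $A$ are as above on each cube of a finite partition of $K$. If $\lambda\notin\sigma(A,\rho)$, then $\lambda\notin\sigma(A_n,\rho_n)$ for large $n$.
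\end{lemma}

\begin{proof}
Otherwise, along a subsequence, there are Bloch solutions $u_n\in H^1_{\theta_n}$ with eigenvalue $\lambda$, $\|u_n\|_{L^2(K)}=1$ and $\theta_n\to\theta$. By \eqref{weak} they are bounded in $H^1_{\rm loc}$. A further subsequence converges weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$ to a nonzero $u\in H^1_\theta$. Then $\rho_nu_n\to\rho u$ weakly in $L^2$, and hence strongly in $H^{-1}$, on every cube. Under either assumption $A_n\nabla u_n\rightharpoonup A\nabla u$ in $L^2_{\rm loc}$. So $u$ is a Bloch solution for $(A,\rho)$, in contradiction with Lemma~\ref{floquet}.
\end{proof}

\begin{lemma}\label{dyadic}
Let $G\in C([0,1];\mathbb C)$, $n\ge1$ and $0<\eta\le1/(9n)$. Suppose that
$$
2^{-n}\|G\|_\infty^2\le\eta,\qquad\sum_I\Big|\int_IG\,dt\Big|^2\le\eta,
$$
where $I$ runs over the dyadic subintervals of $[0,1]$ of length at least $2^{-n}$. Then the propagator $T$ of $y'=G\bar y$ over $[0,1]$ satisfies $\|T-\Id\|\le2\sqrt\eta$.
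\end{lemma}

\begin{proof}
Write the propagator over $I$ as $\Id+X_I$, and define $E_I$ by $X_Iy=\big(\int_IG\,dt\big)\bar y+E_Iy$. If $I'$ and $I''$ are the left and right halves of $I$, then
$$
E_I=E_{I'}+E_{I''}+X_{I''}X_{I'} .
$$
Let $e_l$ and $q_l$ be the sums of $\|E_I\|$ and of $|\int_IG\,dt|^2$ over the intervals of length $2^{-l}$. It follows that
$$
e_{l-1}\le e_l+\frac12\sum_{|I|=2^{-l}}\|X_I\|^2\le e_l+q_l+e_l^2 .
$$
For $|I|=2^{-n}$ the Picard series gives $\|E_I\|\le(2^{-n}\|G\|_\infty)^2$, so $e_n\le\eta$. By downward induction, $e_l\le2\eta+9n\eta^2\le3\eta$ for all $l$. Hence $\|T-\Id\|\le\sqrt{q_0}+e_0\le\sqrt\eta+3\eta\le2\sqrt\eta$.
\end{proof}

The last lemma is the K\"unneth decomposition of a weighted de Rham complex, written in coordinates.

\begin{lemma}\label{product}
Let $p$ be continuous, positive and periodic, and let $\Sigma$ be the spectrum of \eqref{imp}. If $\rho=p(x_1)p(x_2)p(x_3)$ and $\mu=1/\rho$, then $\sigma(\mathcal M)\subset\Sigma+\Sigma+\Sigma$.
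\end{lemma}

\begin{proof}
Fix $\vartheta\in\R$. Let $\phi_n\in H^1_\vartheta$ be an eigenbasis of \eqref{imp}, orthonormal in $\mathcal H=L^2((0,1),p\,dt)$, with eigenvalues $s_n^2\in\Sigma$, $s_n\ge0$. Put $\psi_n=\phi_n'/s_n$ if $s_n>0$. The value $s_1=0$ occurs only for $\vartheta\in2\pi\Z$, and then we let $\psi_1$ be the normalized multiple of $1/p$.

The range of $d/dt$ on $H^1_\vartheta$ is $\mathcal H$ for $\vartheta\notin2\pi\Z$. Otherwise it is the orthogonal complement of $1/p$. So the $\psi_n$ form an orthonormal basis of $\mathcal H$, and
\begin{equation}\label{svd}
(v',\psi_n)_{\mathcal H}=s_n\,(v,\phi_n)_{\mathcal H},\qquad v\in H^1_\vartheta .
\end{equation}

The operator $\mathcal M$ is the direct integral of the operators $\mathcal M(\theta)$ defined by the form $\int_K\rho|\curl E|^2dx$ on $\theta$-quasi-periodic fields. In the variable $x_i$ we use the bases above with $\vartheta=\theta_i$. Expand the components of $E$ in the bases
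$$
\psi\otimes\phi\otimes\phi,\qquad\phi\otimes\psi\otimes\phi,\qquad\phi\otimes\phi\otimes\psi,
$$
and those of $\curl E$ in the same bases with $\phi$ and $\psi$ interchanged. Suppose that $E$ has the coefficient vector $e\in\mathbb C^3$ at the multi-index $(n_1,n_2,n_3)$. By \eqref{svd}, $\curl E$ has there the coefficient vector $s\times e$, where $s=(s_{n_1},s_{n_2},s_{n_3})$. This holds for smooth fields, and by density on the whole form domain. The basis fields belong to that domain.

Thus $\mathcal M(\theta)$ is the orthogonal sum of the matrices $e\mapsto-s\times(s\times e)$, whose eigenvalues are $0$ and $|s|^2$. The set $\Sigma+\Sigma+\Sigma$ is closed and contains all these numbers. It therefore contains $\sigma(\mathcal M)$.
\end{proof}

\end{document}
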